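\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qs}{{}^*\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\hh}{\hat h}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Almost linearly dependent points]{N\'eron--Tate heights and almost linearly dependent points on families of curves}
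\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the algebraic points of a curve of genus $g>1$ which lie close to an $r$-dimensional subspace, in the N\'eron--Tate metric, generate a subgroup of the Jacobian of rank at most linear in $r$. The meaning of `close' depends only on $g$ and $r$, and there is no restriction on the heights or degrees of the points. The uniform Mordell--Lang and Bogomolov theorems give a bound exponential in $r$. We also prove that $n$-tuples of approximate rank $r$ are not Zariski dense in the $n$th fibre power of a family of curves, once $n$ exceeds a bound linear in $r$. Both results rest on equidistribution for real linear relations and a Vojta inequality in many variables. Combined with Ax--Schanuel theorems, these also give a quantitative specialisation theorem for Mordell--Weil lattices over bases of any dimension.
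\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\to S$ be a family of smooth projective curves of genus $g>1$ over $\Qb$. Since the work of Caporaso, Harris and Mazur \cite{CHM}, uniformity questions about the fibres have been studied through the fibre powers $X^n_S$. Dogra \cite{Dog} asked for the least $n$ such that the $n$-tuples generating a subgroup of rank $r$ in the Jacobian are not Zariski dense in $X^n_S$. The theorems of Dimitrov--Gao--Habegger \cite{DGH}, K\"uhne \cite{Ku1} and Yuan \cite{Yuan} give a bound exponential in $r$. Dogra obtained a linear bound over $p$-adic fields when $r$ is small compared with $g$. Stoll \cite{Stoll} had shown that the Zilber--Pink conjecture gives non-density whenever
\begin{equation}\label{eqn:stoll}
(g-1)n>gr+\dim S .
\end{equation}

Proofs of the Zilber--Pink conjecture and of Vojta's conjecture have recently been announced \cite{OAI2}, \cite{OAI3} (see also the account in \cite{DO}). These would settle the question for exact linear relations, and for points of bounded degree. However, the exponential bound has a feature which neither statement provides. Its proof applies to points of any degree which are merely \emph{near} a subgroup of rank $r$ (see \cite{Poonen}, \cite{Ge1}). The purpose of this paper is to prove linear bounds in that generality.

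For a curve $C$ with Jacobian $J$, we define $\iota:C\to J$ by $\iota(P)=(2g-2)P-K_C$. We give $J(\Qb)\otimes\R$ the inner product defined by the N\'eron--Tate height $\hh$ of twice the theta divisor. For an abelian variety $A$ over $\Qb$, we write $h_F(A)$ for the maximum of $1$ and the stable Faltings height. For a tuple $y=(y_1,\ldots,y_n)$ in a real inner product space, we write
\[
\mu_1(y)\geq\ldots\geq\mu_n(y)\geq0
\]
for the eigenvalues of its Gram matrix, and put $\mu_i(y)=0$ for $i>n$. Thus $y$ has rank at most $r$ exactly when $\mu_{r+1}(y)=0$. We think of $y$ as having approximate rank at most $r$ when $\mu_{r+1}(y)$ is small.

\subsection{Approximate rank bounds exact rank}
On an abelian variety, approximate rank says nothing about rank, since independent points can be divided by large integers. Our main result is that on a curve the two agree up to a constant factor.

\begin{theorem}\label{thm:main1}
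For all $g>1$ and $r\geq0$ there is a constant $c=c(g,r)>0$ with the following property. Let $C$ be a curve of genus $g$ over $\Qb$, and let $W\subset J(\Qb)\otimes\R$ be a subspace of dimension at most $r$. Then the points $\iota(P)$, for $P\in C(\Qb)$ satisfying
\[
\min_{w\in W}\hh(\iota(P)-w)\leq c,
\]
generate a subgroup of rank at most $21g^2(r+2g)$. If $J$ is simple, the same holds with $c\cdot h_F(J)$ in place of $c$.
\end{theorem}

There are no exceptional curves and no exceptional points. In particular we obtain a lower bound for regulators which is independent of both the curve and the number field.

\begin{corollary}\label{cor:regulator}
Among any $21g^2(r+2g)+1$ algebraic points of a curve of genus $g>1$ whose images under $\iota$ are linearly independent, there are $r+1$ whose regulator is at least a positive constant depending only on $g$ and $r$.
\end{corollary}

\subsection{Non-density in fibre powers}
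For tuples in general position we prove a sharper statement, in which the permitted error grows with the height of the curve and of each point. Define
\[
P^\flat:=\frac{\iota(P)}{\sqrt{\hh(\iota(P))+h_F(J)}}\in J(\Qb)\otimes\R .
\]

\begin{theorem}\label{thm:main2}
Let $X\to S$ be a family of smooth projective curves of genus $g>1$ over $\Qb$, and let $n\geq1$ and $r\geq0$.
\begin{enumerate}
\item Suppose $(g-1)n\geq 2gr+3g^2$. Then there are $c>0$ and a dense open subset $U\subset X^n_S$ such that
\[
\mu_{r+1}(P_1^\flat,\ldots,P_n^\flat)\geq c
\]
for all $(P_1,\ldots,P_n;s)\in U(\Qb)$.
\item Suppose only that $(g-1)n\geq gr$. Then there are $c$ and $U$ such that the same inequality holds at all points of $U(\Qb)$ with $\hh(\iota(P_i))\geq h_F(J_s)/c$ for every $i$.
\end{enumerate}
\end{theorem}

Part (2) is a many-point form of the inequalities of Mumford and Vojta, with no condition on the ratios of the heights. Its range of $n$ is optimal. In part (1) the coefficient of $r$ is optimal up to a factor of two (see section \ref{sec:sharp}).

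\subsection{Specialisation of Mordell--Weil lattices}
To pass from Theorem \ref{thm:main2} to Theorem \ref{thm:main1} we must treat arbitrary subvarieties of $X^n_S$. We do this with the following result about general abelian schemes.

\begin{theorem}\label{thm:main3}
Let $V$ be a variety over $\Qb$, let $\cA\to V$ be an abelian scheme of relative dimension $g$, and let $x_1,\ldots,x_n\in\cA(V)$ be linearly independent over $\Z$. Suppose that
\[
n>4gr+(4g^2+2)\dim V .
\]
Then there are $c>0$ and a dense open subset $U\subset V$ such that
\[
\mu_{r+1}(x_1(v),\ldots,x_n(v))\geq c\qquad\text{for all }v\in U(\Qb).
\]
If the geometric generic fibre is simple, we may replace $c$ by $c\cdot h_F(\cA_v)$. If its endomorphism ring is $\Z$, it is enough that $n>2r+(2g+1)\dim V$.
\end{theorem}

Here $\hh$ is attached to any symmetric relatively ample line bundle. The choice does not matter, since any two of these heights are bounded by constant multiples of one another.

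\subsection{Relation to the Zilber--Pink and relative Bogomolov conjectures}
Theorems \ref{thm:main2} and \ref{thm:main3} are cases of the Zilber--Pink conjecture in which subgroups are thickened by points of small height. In a fixed group such statements go back to \cite{Poonen} and \cite{Hab2}. In families, Ge \cite{Ge2} bounds the height of points near flat subgroups, and Barroero, Capuano, Ge and Tropeano \cite{BCGT} deduce finiteness for points on them. Both results hold outside a degeneracy locus, which is the whole of $X^n_S$ when $r>1$.

When $r=0$, Theorem \ref{thm:main3} is a case of the relative Bogomolov conjecture \cite{DGH2}, which extends a conjecture of Zhang \cite{ZhICM}. For products of elliptic curves, see \cite{DM} and \cite{Ku2}. We do not prove that conjecture in general, because we need $n$ to be large compared with $g$. Nor do we reach the threshold \eqref{eqn:stoll} for thickened subgroups, and our constants $c$ are not effective. We make no use of the announced results \cite{OAI1}, \cite{OAI2}, \cite{OAI3}, and have not compared our method with theirs.

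\subsection{Comparison with earlier methods}
Given a generic sequence of counterexamples, we pass to the limit of the normalised Gram matrices. Its kernel $R$ is a space of \emph{real} linear relations. The use of real limits of relations is due to Habegger \cite{Hab1}. We then separate the points of height $O(h_F)$ from the larger ones. Treating the two classes independently is what costs the factor of two.

For the first class we use the equidistribution theory of Yuan and Zhang \cite{YZ}, with real coefficients as in the work of DeMarco and Mavraki \cite{DM}. As in \cite{Ullmo} and \cite{Zh98}, the contradiction comes from two limit measures with different zeros. Here the second measure is obtained by shrinking $R$ until it kills a chosen tangent vector, which costs at most $2g$ relations.

For the second class we use the method of Vojta \cite{Vojta}, Faltings \cite{Fal91} and R\'emond \cite{Rem}. Proposition \ref{prop:vojta} is a version of R\'emond's generalised Vojta inequality, which we prove in full because the abelian variety varies. The usual descent on subvarieties is replaced by working over fields of numbers of small height in an ultrapower, in the spirit of \cite{CH}.

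\subsection{Notation}
Varieties are irreducible. We write $h$ for the absolute logarithmic Weil height. Sums over the places $v$ of a number field carry the usual normalising weights. We often use the inequality $\mu_{r+1}(Ty)\leq\|T\|^2\mu_{r+1}(y)$, valid for any real matrix $T$ by the min--max principle.

\section{Generic points, real relations and the Betti map}\label{sec:setup}

In sections \ref{sec:setup} to \ref{sec:large}, $S$ is a smooth quasi-projective variety over $\Qb$ with a quasi-finite morphism to the moduli space $\mathbb A_g$ of principally polarised abelian varieties with level $3$ structure. We let $\cA\to S$ be the induced abelian scheme, $\cA^n$ its $n$th fibre power, and $L$ a symmetric, rigidified, relatively very ample line bundle on $\cA$.

After shrinking $S$, we may assume that $L$ embeds $\cA$ in $\mathbb P^N\times S$, and that $h_F(\cA_s)$ is comparable to $1+h(s)$ for a fixed projective embedding of $S$ \cite{Fal83}. By the Silverman--Tate theorem \cite{Sil}, \cite[Appendix A]{DGH},
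\begin{equation}\label{eqn:ST}
|\hh(y)-h(y)|=O(h_F(\cA_s))\qquad(y\in\cA_s(\Qb)),
\end{equation}
uniformly in $s$ and $y$.

\subsection{Generic points}
Fix a non-principal ultrafilter on the set of indices $\nu\in\mathbb N$, and let $\Qs$ be the corresponding ultrapower of $\Qb$. It is algebraically closed, and we fix an isomorphism $\Qs\simeq\C$ over $\Qb$. A point over $\Qs$ is represented by a sequence of $\Qb$-points, and its height is a sequence of real numbers. A projective variety $Y$ over $\Qs$ is represented by a sequence $Y_\nu$, almost all of which are irreducible with the same dimension and intersection numbers as $Y$.

The phrase `almost all' and the symbols $\lim$, $O$, $o$, $\asymp$ refer to the ultrafilter. We usually suppress $\nu$, and `fixed' means independent of $\nu$. Any two positive sequences satisfy exactly one of $m=o(m')$, $m\asymp m'$, $m'=o(m)$.

A $\Qs$-point of a variety over $\Qb$ is \emph{generic} if it lies in no proper closed subset defined over $\Qb$. There are only countably many such subsets. Hence, if a non-negative function on $\Qb$-points has infimum zero on every dense open set, then it has limit zero at some generic point.

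For a sequence $m\to\infty$, define
\[
F(m):=\{\alpha\in\Qs: h(\alpha)=o(m)\}.
\]
By the standard height estimates for sums, products and roots of polynomials, this is an algebraically closed field containing $\Qb$. The \emph{locus} of a point over an algebraically closed subfield of $\Qs$ is the smallest subvariety defined over that field which contains it.

\begin{definition}
Let $s\in S(\Qs)$, and let $y_1,\ldots,y_n$ be sequences of vectors in $\cA_{s_\nu}(\Qb)\otimes\R$ of height $O(1)$. Their \emph{relation space} is the kernel $R\subset\R^n$ of the limit of their Gram matrices.
\end{definition}

If $\lim\mu_{r+1}(y)=0$, then $R$ has codimension at most $r$.

\subsection{The Betti map}
Locally on $\cA(\C)$ we have coordinates $z=\alpha+\tau\beta\in\C^g$, where $\tau$ is the period matrix and $\alpha,\beta\in\R^g$ are the Betti coordinates. The form
\[
\theta:=d\alpha+\tau\,d\beta=dz-d\tau\cdot\beta
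\]
is a well-defined $\C$-linear projection from the tangent space of $\cA$ onto $\Lie\cA_s$. For $\lambda\in\R^n$ put $\theta_\lambda:=\sum\lambda_i\,\mathrm{pr}_i^*\theta$ on $\cA^n(\C)$.

\begin{definition}
Let $Z$ be a complex variety with a morphism to $\cA^n$, and let $R\subset\R^n$ be a subspace. We say that $R$ is \emph{immersive} at a smooth point $z\in Z(\C)$ if no nonzero vector in $T_zZ$ is killed by $\theta_\lambda$ for all $\lambda\in R$.
\end{definition}

The common kernel of these forms is the kernel of the differential of the local real analytic map $(\sum\lambda_i\alpha_i,\sum\lambda_i\beta_i)_{\lambda\in R}$. So if $R$ is immersive somewhere, it is immersive on a dense open subset of $Z(\C)$. If it is nowhere immersive, then on a dense open subset the fibres of this map are complex manifolds of positive dimension. We call their connected components \emph{leaves}.

An element $\lambda\in\Z^n$ defines a homomorphism $\cA^n\to\cA$. By the theorem of the cube, $\lambda\lambda^t\mapsto\lambda^*L$ extends to a linear map $B\mapsto L_B$ from real symmetric $n\times n$ matrices to $\R$-line bundles on $\cA^n$. The curvature of the canonical metric of $L$ is a positive definite Hermitian form in $\theta$ (see \cite[\S2]{DGH}). Hence, if $B$ is positive semidefinite, the curvature $\omega_B$ of $L_B$ is semipositive. It is strictly positive on $T_zZ$ exactly when the image of $B$ is immersive at $z$. The canonical height of $x\in\cA^n(\Qb)$ with respect to $L_B$ is $\hh_B(x)=\tr(B\cdot\mathrm{Gram}(x))$.

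\subsection{Two consequences of Ax--Schanuel}
For a simple complex abelian variety $A$ of dimension $g$, put $\kappa:=\rk\End(A)/g$. Then $\kappa\leq2$, and $\Hom(A',A)$ has rank $\kappa\dim A'$ for every abelian subvariety $A'\subset A^n$.

In the next two lemmas, $\cL\subset\cA^n(\C)$ is a connected, locally closed complex submanifold of positive dimension on which $\theta_\lambda$ vanishes for all $\lambda$ in a subspace $R\subset\R^n$.

\begin{lemma}\label{lemma:ax}
Suppose $\cL\subset A^n$, where $A$ is a simple fibre of $\cA$. Let $\Lambda':=\{\lambda\in\Q^n:\theta_\lambda|_{\cL}=0\}$. Then $\Lambda'\neq\Q^n$, and
\[
n-\dim\Lambda'\leq\kappa\left(\dim\cL^{\Zar}+g\dim\bigl(\R^n/(R+\Lambda'_\R)\bigr)\right).
\]
\end{lemma}
\begin{proof}
The first claim holds because $\dim\cL>0$. Let $A'$ be the smallest abelian subvariety of $A^n$ with a coset containing $\cL$. Then $\Q^n/\Lambda'$ injects into $\Hom(A',A)\otimes\Q$, so $n-\dim\Lambda'\leq\kappa\dim A'$. Ax's theorem \cite{Ax} says that, if the tangent spaces of $\cL$ lie in a linear subspace $T$ of $\Lie A^n$, then
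\[
\dim A'\leq\dim\cL^{\Zar}+\dim T-\dim\cL .
\]
We apply this with $T=(R+\Lambda'_\R)^\perp\otimes_\R\Lie A$.
\end{proof}

\begin{lemma}\label{lemma:gao}
Suppose $\cL$ is not contained in a fibre of $\cA^n\to S$. Suppose that it contains a point $z\in A^n$, where $A$ is a simple fibre of $\cA$ and the coordinates of $z$ are linearly independent over $\Z$. Then
\[
n\leq\kappa\left(\dim\cL^{\Zar}+g\codim R\right).
\]
\end{lemma}
\begin{proof}
Regard $\cL$ as an analytic subset of the universal abelian variety over $\mathbb A_{gn}$, and lift it locally to a subset $\widetilde{\cL}$ of the uniformising space, with coordinates $(z,\tau)$. Let $F$ be the smallest bi-algebraic subvariety containing $\cL$. Gao's weak Ax--Schanuel theorem \cite{Gao1} states that
\[
\dim F\leq\dim\cL^{\Zar}+\dim\widetilde{\cL}^{\Zar}-\dim\cL .
\]
The image $F_0$ of $F$ in $\mathbb A_{gn}$ is bi-algebraic. After a finite base change, $F$ is the translate of an abelian subscheme over $F_0$ by a torsion section and a constant section of the fixed part \cite[\S5]{Gao2}.

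Here $F_0$ has positive dimension, lies in the diagonal image of $\mathbb A_g$, and contains the point corresponding to $A^n$. So the abelian scheme over $F_0$ is a power of a generically simple, non-isotrivial one, and has no fixed part. Thus $z$ lies in a torsion coset of an abelian subvariety $A'\subset A^n$ of dimension $\dim F-\dim F_0$. Since the coordinates of $z$ are independent, $n\leq\kappa\dim A'$.

On $\widetilde{\cL}$ we have $\sum\lambda_iz_i=\alpha_\lambda+\tau\beta_\lambda$ for $\lambda\in R$, with $\alpha_\lambda$ and $\beta_\lambda$ constant. Hence $\dim\widetilde{\cL}^{\Zar}\leq\dim F_0+g\codim R$, and the lemma follows.
\end{proof}

\section{Points of moderate height}\label{sec:moderate}

\subsection{Review of adelic line bundles}
Let $Z$ be a smooth quasi-projective variety of dimension $d$ over a totally imaginary number field $K\subset\C$. We normalise heights and arithmetic intersection numbers to be independent of $K$. We use the following results of Yuan and Zhang \cite[\S\S5.2--5.4, 6.1--6.2]{YZ}.
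\begin{enumerate}
\item[(a)] The bundle $L$ has a canonical nef adelic extension $\overline L$, with height function $\hh$, which satisfies the theorem of the cube. Hence $\overline L_B$ is a nef adelic $\Q$-line bundle when $B$ is rational and positive semidefinite. Given a morphism $Z\to\cA^n$, its geometric self-intersection number on $Z$ is $L_B^d=\int_{Z(\C)}\omega_B^d$.
\item[(b)] Let $\overline N$ and $\overline N'$ be nef adelic $\Q$-line bundles on $Z$, and suppose
\[
\upsilon:=\overline N^{d+1}-(d+1)\overline N^d\cdot\overline N'>0 .
\]
Then the essential minimum of the height of $\overline N-\overline N'$ is positive. It is at least $\upsilon/((d+1)\mathrm{vol}(N-N'))$. The geometric volume $\mathrm{vol}$ equals the self-intersection number when $N-N'$ is nef.
\end{enumerate}
Statement (b) combines the arithmetic Siu inequality with the fundamental inequality. All intersection numbers below are polynomials in the entries of $B$, and we define them for real $B$ by continuity.

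\subsection{Equidistribution for real relations}

\begin{proposition}\label{prop:equi}
Let $Z$ be a smooth quasi-projective variety over $\Qb$ of dimension $d\geq1$, with a morphism to $\cA^n$. Let $(x_1,\ldots,x_n;s)$ be the image of a generic point $\zeta$ of $Z$, and put $m_0:=h_F(\cA_s)$. Suppose $\hh(x_i)=O(m_0)$ for all $i$, and let $R$ be the relation space of the $x_i/\sqrt{m_0}$.

If a subspace $R'\subset R$ is immersive at some point of $Z(\C)$, then it is immersive at every point where $R$ is.
\end{proposition}
\begin{proof}
Let $B_0$ be the orthogonal projection onto either $R$ or $R'$. Then $L_{B_0}^d>0$, and $\lim\hh_B(x)/m_0$ is a linear function of $B$ which vanishes at $B_0$. Let $B$ range over rational positive definite matrices near $B_0$. Let $\overline N_B$ be $\overline L_B$ with its archimedean metrics scaled so that its height function is $\hh_B+1$. It is nef, and
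\[
\overline N_B^{d+1}=\overline L_B^{d+1}+(d+1)L_B^d\geq(d+1)L_B^d .
\]

Let $\overline H$ be the pullback of the Fubini--Study line bundle under the projective embedding of $S$. By (b), there is $\epsilon>0$, independent of $B$, such that $\overline N_B-\epsilon\overline H$ has positive essential minimum. Thus $\hh_B(x)+1\geq\epsilon h(s)$ for almost all $\nu$. If $m_0\to\infty$, then dividing by $m_0$ and letting $B\to B_0$ gives a contradiction. So $m_0=O(1)$, and $\lim\hh_{B_0}(x)=0$.

Let $u$ be a smooth, compactly supported real function on $Z(\C)$, and let $u(\zeta)$ denote its average over the Galois orbit of $\zeta$ over $K$. The trivial bundle, metrised so as to have this height function, is a difference $\overline E-\overline E'$ of nef bundles. For small rational $t>0$, apply (b) to $\overline N=\overline N_B+t\overline E$ and $\overline N'=t\overline E'$. We have
\[
\upsilon=\overline N_B^{d+1}+(d+1)\,t\int u\,\omega_B^d+O(t^2)>0,
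\]
with an implied constant independent of $B$. Therefore
\[
\lim\bigl(\hh_B(x)+1+t\,u(\zeta)\bigr)\geq1+\frac{t}{L_B^d}\int u\,\omega_B^d-O(t^2).
\]
Let $B\to B_0$, then let $t\to0$, and repeat the argument with $-u$. We obtain
\[
\lim u(\zeta)=\frac1{L_{B_0}^d}\int u\,\omega_{B_0}^d .
\]
The left side does not depend on the choice of $B_0$. So the two continuous forms $\omega_{B_0}^d$ are positive multiples of one another, and have the same zeros.
\end{proof}

We apply this in the following way. For a nonzero tangent vector $w\in T_zZ$, define
\[
R_w:=\{\lambda\in R:\theta_\lambda(w)=0\}.
\]
This has codimension at most $2g$ in $R$, and is not immersive at $z$. So under the hypotheses of Proposition \ref{prop:equi},
\begin{equation}\label{eqn:trick}
\text{if $R$ is immersive at $z$, then $R_w$ is nowhere immersive.}
\end{equation}

\section{Points of large height}\label{sec:large}

Let $s\in S(\Qs)$, $A:=\cA_s$ and $m_0:=h_F(A)$. Let $m_1,\ldots,m_k$ be sequences with $m_{j-1}=o(m_j)$ for $1\leq j\leq k$. Partition $\{1,\ldots,n\}$ into nonempty blocks $I_1,\ldots,I_k$, with $1\in I_1$, and write $j(i)$ for the block containing $i$.

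Let $x\in A^n(\Qs)$ satisfy $\hh(x_i)\asymp m_{j(i)}$. The variety $A$ is defined over each $F(m_j)$. Let $Y_j\subset A^{I_j}$ be the locus of $(x_i)_{i\in I_j}$ over $F(m_j)$, and put
\[
Y:=\prod_jY_j,\qquad d_j:=\dim Y_j,\qquad d:=\dim Y.
\]
By \eqref{eqn:ST}, $h(x_i)\asymp m_{j(i)}$, so each $d_j$ is positive.

\begin{proposition}\label{prop:vojta}
The relation space $R$ of the vectors $x_i/\sqrt{m_{j(i)}}$ is nowhere immersive on the complex variety $Y$. It is also nowhere immersive on $Y_\nu$ for almost all $\nu$.
\end{proposition}

We use Faltings' product theorem \cite{Fal91}, in the explicit form due to Evertse \cite{Ev}. Given $d_1,\ldots,d_k$ and $\eta>0$, there is a constant $C$ with the following property. Let $f$ be a nonzero form over $\Qb$ on $\prod\mathbb P^{d_j}$, of multidegree $(e_j)$ with $e_j/e_{j+1}\geq C$. Suppose its index at a point $(\xi_j)$, with respect to $(e_j)$, exceeds $\eta$. Then some $\xi_j$ lies on a proper subvariety $Z_j\subset\mathbb P^{d_j}$ with
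\[
\deg Z_j\leq C,\qquad e_j\,h(Z_j)\leq C\,(h(f)+e_1+\ldots+e_k).
\]
(The case $k=1$ follows from the case $k=2$, by adding a dummy factor $\mathbb P^1$ and a point of very large height on it.)

\begin{proof}[Proof of Proposition \ref{prop:vojta}]
Let $G$ be the limit Gram matrix, and let $\Pi_0$ be the orthogonal projection onto $R=\ker G$. It is enough to prove that $L_{\Pi_0}^d\cdot Y=0$, since this number is the integral of $\omega_{\Pi_0}^d$ over $Y$, and over almost all $Y_\nu$. Suppose that it is positive.

\emph{Step 1: the line bundles.} Let $H:=\mathrm{pr}_1^*L$. Fix a rational $\epsilon>0$ so small that
\begin{equation}\label{eqn:siu}
L_\Pi^d\cdot Y-d\,\epsilon\,L_\Pi^{d-1}\cdot H\cdot Y>0
\end{equation}
for $\Pi=\Pi_0$. Since $G_{11}>0$ and $\tr(\Pi_0G)=0$, we can fix a rational orthogonal projection $\Pi$ satisfying both \eqref{eqn:siu} and
\begin{equation}\label{eqn:trace}
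\tr(\Pi G)<\epsilon\,G_{11}.
\end{equation}
Fix an integer $q>0$ such that $q\Pi$ and $q\epsilon$ are integral. Put
\[
\Delta:=m_k^2,\qquad a_j:=\lfloor\sqrt{\Delta/m_j}\rfloor,\qquad\delta_j:=q^2a_j^2 .
\]
Then $\lim\delta_jm_j/\Delta=q^2$, $\delta_j/\delta_{j+1}\to\infty$ and $\delta_1m_0=o(\Delta)$.

Let $a$ be the diagonal matrix with entries $a_{j(i)}$, and define endomorphisms $\phi:=q\Pi a$ and $\psi:=q(1-\Pi)a$ of $A^n$. Put
\[
M:=\phi^*L^{\boxtimes n}-\epsilon\delta_1H,\qquad M':=\psi^*L^{\boxtimes n}+\epsilon\delta_1H .
\]
Since $\phi^t\phi+\psi^t\psi=q^2a^2$, the bundle $M+M'$ is isomorphic to $\mathcal O(\delta)$, the restriction to $A^n\subset(\mathbb P^N)^n$ of the bundle of multidegree $(\delta_{j(i)})_i$.

Multiply the pullbacks under $\psi$ of the Segre coordinates by the $(\epsilon\delta_1)$th powers of the coordinates on the first factor. This gives a fixed number of sections $(\sigma_p)_p$ of $M'$ without common zeros. By \eqref{eqn:ST}, for all $y\in A^n$,
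\begin{equation}\label{eqn:sigma}
h(\sigma(y))=\sum_i\hh(\psi(y)_i)+\epsilon\delta_1\hh(y_1)+O(\delta_1m_0).
\end{equation}
In particular, by \eqref{eqn:trace},
\[
\lim\frac{h(\sigma(x))}\Delta=q^2\bigl(\tr((1-\Pi)G)+\epsilon G_{11}\bigr)>q^2\tr G=\lim\frac1\Delta\sum_i\delta_{j(i)}h(x_i).
\]
We will obtain a contradiction by proving that
\begin{equation}\label{eqn:goal}
h(\sigma(x))\leq\sum_i\delta_{j(i)}h(x_i)+o(\Delta).
\end{equation}

\emph{Step 2: coordinates on $Y$.} In each factor $\mathbb P^N$ choose a standard affine chart containing $x_i$, and let $Y^\circ=\prod Y_j^\circ$ be the corresponding affine part of $Y$. By projective Noether normalisation, there is a tuple $\xi_j$ of $d_j$ fixed integral linear forms in the affine coordinates of block $j$, such that each affine coordinate $z$ on $Y_j^\circ$ has minimal polynomial
\begin{equation}\label{eqn:noether}
z^b+c_1(\xi_j)z^{b-1}+\ldots+c_b(\xi_j),\qquad c_l\in F(m_j)[\xi_j],\quad\deg c_l\leq l.
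\end{equation}
This has two consequences.

First, there are numbers $C_{j,v}\geq1$ with $\sum_v\log C_{j,v}=o(m_j)$, such that at each place $v$
\begin{equation}\label{eqn:growth}
|z|_v\leq C_{j,v}\max(1,|\xi_j|_v)\quad\text{on }Y_j^\circ .
\end{equation}
So the set $\Sigma$ of points $y\in Y^\circ(\Qb)$ at which all entries of all $\xi_j$ are roots of unity is Zariski dense, and satisfies $h(y_i)=o(m_{j(i)})$ uniformly.

Second, the entries of $\xi_j(x)$ are algebraically independent over $F(m_j)$, so $z(x)$ is a simple root of \eqref{eqn:noether}. Hence $\xi-\xi(x)$ is a system of local parameters for $Y$ at $x$. Recentre \eqref{eqn:noether} at $x$ and divide it by its $z$-derivative at $x$. The result has fixed degree and coefficients of height $O(m_j)$. By the implicit function theorem at each place, there are therefore radii $0<\varrho_{j,v}\leq1$, with $\sum_v\log(1/\varrho_{j,v})=O(m_j)$, such that the expansion $z=\sum_\gamma z_\gamma(\xi_j-\xi_j(x))^\gamma$ satisfies
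\begin{equation}\label{eqn:eisenstein}
\max_{\gamma\neq0}|z_\gamma|_v\,\varrho_{j,v}^{|\gamma|}\leq1\quad(v\nmid\infty),\qquad
\sum_{\gamma\neq0}|z_\gamma|_v\,\varrho_{j,v}^{|\gamma|}\leq1\quad(v\mid\infty).
\end{equation}

\emph{Step 3: the auxiliary section.} Since $Y$ is a product, the endomorphism $qa$ multiplies its homology class by $\prod\delta_j^{d_j}$. Also $M=(qa)^*(L_\Pi-\epsilon H)$. By \eqref{eqn:siu} and Siu's inequality \cite[Theorem 2.2.15]{Laz}, there is a fixed $c_0>0$ such that
\[
h^0(Y,\ell M)\geq c_0\,h^0(Y,\mathcal O(\ell\delta))
\]
for all large $\ell$. From now on $\ell$ is sufficiently large in terms of $\nu$.

Choose a set $\mathcal B$ of monomials forming a basis of $H^0(Y,\mathcal O(\ell\delta))$, and measure the heights of sections by their coefficients in this basis. Let $\mathcal E$ be the space of tuples $u=(u_p)_p$ of such sections satisfying
\begin{equation}\label{eqn:system}
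u_p\,\sigma_{p'}^\ell=u_{p'}\,\sigma_p^\ell\quad\text{on }Y,\text{ for all }p,p'.
\end{equation}
It contains $(\varsigma\sigma_p^\ell)_p$ for every $\varsigma\in H^0(Y,\ell M)$. So $\dim\mathcal E$ is at least a fixed positive proportion of the number of unknown coefficients.

The space $\mathcal E$ is cut out by the linear equations obtained by evaluating \eqref{eqn:system} at the points $y\in\Sigma$. Each has height at most
\[
\ell\Bigl(\sum_i\delta_{j(i)}h(y_i)+h(\sigma(y))\Bigr)=\ell\cdot o(\Delta).
\]
Here we use \eqref{eqn:ST}, \eqref{eqn:sigma} and the inequality $\sum_i\hh(\psi(y)_i)\leq\sum_i\delta_{j(i)}\hh(y_i)$. Choosing a basis of the equations among these, we find that the height of the subspace $\mathcal E$ is at most $\dim\mathcal E\cdot\ell\cdot o(\Delta)$.

Now $\mathcal E$ is defined over a number field independent of $\ell$. By the Bombieri--Vaaler form of Siegel's lemma \cite{BV}, it contains a nonzero vector of height at most $h(\mathcal E)/\dim\mathcal E$ plus a constant depending only on that field. For large $\ell$ we obtain $u\in\mathcal E$ with
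\[
u\neq0,\qquad h(u)=\ell\cdot o(\Delta).
\]

\emph{Step 4: the index is small.} Choose $p$ with $\sigma_p(x)\neq0$. By \eqref{eqn:system}, $u_p\neq0$. Regard all the $u_{p'}$ as functions on $Y^\circ$. Define the index of a power series in $\xi-\xi(x)$ to be the minimum of $\sum_j|\gamma_j|/(\ell\delta_j)$ over the exponents $\gamma=(\gamma_j)_j$ which occur in it.

Let $f\in\Qb[\xi]$ be the norm of $u_p$ under the finite map $\xi:Y^\circ\to\mathbb A^d$, whose degree is fixed. By \eqref{eqn:growth}, $f$ has degree $O(\ell\delta_j)$ in $\xi_j$. Bounding its coefficients at each place by its maximum on the unit polydisc, we also get
\[
h(f)=O\Bigl(h(u)+\log\#\mathcal B+\sum_j\ell\delta_j\sum_v\log C_{j,v}\Bigr)=\ell\cdot o(\Delta).
\]
The function $u_p$ divides $f$ on $Y^\circ$, so its index is at most that of $f$.

Suppose the index of $f$ exceeds a fixed positive number. Then the product theorem places some $\xi_j(x)$ on a proper subvariety of $\mathbb P^{d_j}$ of degree $O(1)$ and height $o(\Delta)/\delta_j=o(m_j)$. The Chow form of this subvariety is defined over $F(m_j)$, which contradicts the algebraic independence of the entries of $\xi_j(x)$. So the index of $u_p$ is $o(1)$. If $\gamma$ is an exponent realising it, then
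\begin{equation}\label{eqn:index}
\sum_j|\gamma_j|\,m_j=\ell\cdot o(\Delta).
\end{equation}

\emph{Step 5: conclusion.} Let $w_{p'}$ be the coefficient of $(\xi-\xi(x))^\gamma$ in $u_{p'}$. We have $u_{p'}=u_p\cdot(\sigma_{p'}/\sigma_p)^\ell$, and the second factor is regular at $x$. By the minimality of $\gamma$,
\[
w_{p'}=w_p\cdot(\sigma_{p'}/\sigma_p)(x)^\ell,\qquad w_p\neq0 .
\]
So the projective point $(w_{p'})_{p'}$ has height $\ell\,h(\sigma(x))$.

Let $\|x_i\|_v$ be the maximum of $1$ and the absolute values of the affine coordinates of $x_i$. By \eqref{eqn:eisenstein},
\[
|w_{p'}|_v\leq|u|_v\prod_i\|x_i\|_v^{\ell\delta_{j(i)}}\prod_j\varrho_{j,v}^{-|\gamma_j|}
\]
at finite places. The same holds at infinite places with an extra factor $\#\mathcal B\cdot2^{n\ell\delta_1}$. Taking logarithms, summing over $v$ and using \eqref{eqn:index} gives \eqref{eqn:goal}.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:curves}

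The theorem is unaffected by a finite \'etale cover of $S$, and is preserved by dominant base change. So we may assume that $S$ is a smooth locally closed subvariety of the moduli space of curves with level $3$ structure. By Torelli's theorem, the Jacobian $\cA\to S$ is then as in section \ref{sec:setup}, after shrinking $S$. For a finite set $I$, we map $X^I_S$ to $\cA^I$ by $\iota$.

\subsection{A criterion for immersivity}
For a subspace $R\subset\R^I$, let $c_i\in R^*$ be the coordinate functionals. For $T\subset I$, let $\rk_R(T)$ be the rank of $(c_i)_{i\in T}$.

\begin{definition}
We call $R$ \emph{balanced} if $\#T\leq g\cdot\rk_R(T)$ for all $T\subset I$.
\end{definition}

For a complex fibre $C=X_s$, let $\Gamma\subset\Lie\cA_s=\C^g$ be the image of the tangent bundle of $C$ under $d\iota$. This is the cone over the canonical image of $C$. It contains $0$ and spans $\C^g$ over $\R$.

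\begin{lemma}\label{lemma:rado}
Let $R$ be balanced.
\begin{enumerate}
\item For every complex fibre $C$, $R$ is immersive at some point of $C^I$.
\item If $g(\dim R-g)\geq\#I$, then $R$ is immersive at some point of $X^I_S(\C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we need $v_i\in\Gamma$ such that the $c_i\otimes v_i$ are linearly independent in $R^*\otimes_\R\C^g$. By Rado's theorem \cite{Rado}, a finite family of subsets of a vector space has linearly independent representatives if the union of any $t$ of them has rank at least $t$. The union of the sets $c_i\otimes\Gamma$, for $i\in T$, has rank $g\cdot\rk_R(T)$. This proves (1).

For (2), we use the idea of Andr\'e, Corvaja and Zannier \cite{ACZ} of replacing the Betti coordinates by free variables. Let $e_1,\ldots,e_g\in R^*$ be general. Their common kernel $R_1$ satisfies $\rk_{R_1}(T)=\min(\rk_R(T),\dim R-g)$, so it is balanced. Choose $s\in S(\C)$ at which $d\tau$ is injective, and let $C=X_s$. By (1), there is $P\in C^I$ whose tangent directions $v_i$ make the $c_i\otimes v_i$ independent modulo $\langle e_1,\ldots,e_g\rangle\otimes\C^g$.

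For $b\in(\C^g)^I$ and a point of $\widetilde C^I$, where $\widetilde C$ is the universal cover, consider the linear map
\[
\theta^b:=\sum_ic_i\otimes(dz_i-d\tau\cdot b_i)
\]
from the tangent space of $X^I_S$ to $R^*\otimes\C^g$. We must show that it is injective at some point when $b=\beta$.

Let $\varepsilon_1,\ldots,\varepsilon_g$ be the standard basis of $\C^g$, and choose $b$ with $\sum c_i\otimes b_i=\sum e_l\otimes\varepsilon_l$. Split the tangent space at a lift of $P$ as $T_PC^I\oplus T_sS$. After rescaling the second summand by $1/t$, the map $\theta^{tb}$ tends as $t\to\infty$ to
\[
((t_i)_i,\varpi)\mapsto\sum_it_i\,c_i\otimes v_i-\sum_le_l\otimes d\tau(\varpi)\varepsilon_l .
\]
This limit is injective. Hence $\theta^{tb}$ is injective there for large $t$.

The maximal minors of $\theta^b$ are holomorphic on $\widetilde C^I$ and polynomial in $b$, and $\beta_i=(\tau-\bar\tau)^{-1}(z_i-\bar z_i)$. Suppose that they vanish identically for $b=\beta$. By complexification, they still vanish when the $\bar z_i$ are evaluated at a second, independent point of $\widetilde C^I$. The values of $\bar z_i$ on $\widetilde C$ contain a translate of a lattice, so they are Zariski dense in $\C^g$. The minors therefore vanish for all $b$, a contradiction.
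\end{proof}

\begin{lemma}\label{lemma:Rw}
Suppose $I\neq\emptyset$, $R$ is balanced, and $g(\dim R-3g)\geq\#I$. Then there are $z\in X^I_S(\C)$ and a nonzero tangent vector $w$ at $z$, such that $R$ is immersive at $z$ and $R_w$ is immersive at some point of $X^I_S(\C)$.
\end{lemma}
\begin{proof}
We take $w$ tangent to a fibre, with components $y_i\in\Gamma$. Then $R_w$ is the kernel of $\lambda\mapsto\sum\lambda_iy_i$. For $T\subset I$, consider the real linear map
\[
R\to\R^T\oplus\C^g,\qquad\lambda\mapsto\Bigl((\lambda_i)_{i\in T},\sum_i\lambda_iy_i\Bigr).
\]
For general $y\in(\C^g)^I$ it has rank $\min(\dim R,\rk_R(T)+2g)$. Each $y_i$ enters its matrix through a term of rank one, so its minors are affine linear in each $y_i$. Since $\Gamma$ spans $\C^g$ as a real affine space, the same rank is attained for some $y\in\Gamma^I$.

By real analyticity, this rank is attained for all $T$ on a dense open subset of the relative tangent bundle of $X^I_S(\C)$. On that subset,
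\[
\rk_{R_w}(T)\geq\min(\dim R-2g,\rk_R(T))\geq\#T/g .
\]
So $R_w$ is balanced, and $g(\dim R_w-g)\geq\#I$. Lemma \ref{lemma:rado}(2) now applies to both $R$ and $R_w$. As $R$ is immersive on a dense open set, we can choose $z$ in that set.
\end{proof}

\subsection{Completion of the proof}
Suppose that the theorem fails. Then there is a generic point $(P_1,\ldots,P_n;s)$ of $X^n_S$ such that the limit Gram matrix of the $P_i^\flat$ has rank at most $r$. Put $x_i:=\iota(P_i)$ and $m_0:=h_F(\cA_s)$. Call $i$ \emph{moderate} if $\hh(x_i)=O(m_0)$, and \emph{large} otherwise. Let $n_0$ and $n_1$ be the numbers of moderate and large indices.

In part (1), either $(g-1)n_0\geq gr+3g^2$ or $(g-1)n_1>gr$. In part (2) we may choose the generic point so that all indices are large. So it is enough to rule out the following cases:
\begin{enumerate}
\item[(i)] $(g-1)n_0\geq gr+3g^2$;
\item[(ii)] $n_1\geq1$ and $(g-1)n_1\geq gr$.
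\end{enumerate}

For $I\subset\{1,\ldots,n\}$, let $R_I$ be the relation space of $(P_i^\flat)_{i\in I}$, and put
\[
f(I):=g\dim R_I-\#I\geq(g-1)\#I-gr .
\]
For $T\subset I$ we have $\rk_{R_I}(T)=\dim R_I-\dim R_{I-T}$, and hence
\[
g\cdot\rk_{R_I}(T)-\#T=f(I)-f(I-T).
\]
So $R_I$ is balanced whenever $I$ maximises $f$ among its subsets. The normalisations in Propositions \ref{prop:equi} and \ref{prop:vojta} differ from $P_i^\flat$ by factors with finite positive limits. This only rescales the coordinates of $R_I$, which affects neither its dimension nor the property of being balanced.

In case (i), let $I$ maximise $f$ among sets of moderate indices. Then $f(I)\geq3g^2$, so Lemma \ref{lemma:Rw} applies. Its conclusion contradicts \eqref{eqn:trick} for $Z=X^I_S$.

In case (ii), the set of all large indices has $f\geq0=f(\emptyset)$. So some nonempty $I$ maximises $f$ among sets of large indices. Divide $I$ into blocks according to the order of magnitude of $\hh(x_i)$, and let $Y$ and $R$ be as in section \ref{sec:large}. The curve $C=X_s$ is defined over $F(m_1)$, so $Y\subset\iota(C)^I$.

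The restriction of $\theta_\lambda$ to the fibres is algebraic. So by Lemma \ref{lemma:rado}(1), the points of $X^I_S(\C)$ at which $R$ is not immersive on the fibre form a proper Zariski closed subset. Its $\Qb$-points are not Zariski dense, so $(P_i)_{i\in I}$ lies outside it for almost all $\nu$. Moreover $\iota$ is unramified, each $x_i$ is a smooth point of $\iota(C)$ by genericity, and $(x_i)_{i\in I}$ is a smooth point of $Y$. Hence $R$ is immersive at a point of $Y_\nu$ for almost all $\nu$. This contradicts Proposition \ref{prop:vojta}, and completes the proof of Theorem \ref{thm:main2}.

\section{Proof of Theorem \ref{thm:main3}}\label{sec:sections}

Let $\cA\to S$ be as in section \ref{sec:setup}, with simple geometric generic fibre. Let $s$ be a generic point of $S$, and put $A:=\cA_s$, $m_0:=h_F(A)$ and $\kappa:=\rk\End(A)/g$.

Let $\Lambda\subset A(\Qs)\otimes\Q$ be a subspace of finite dimension $n$. A basis of $\Lambda$ consisting of points of $A(\Qs)$ gives a point of $A^n$, and identifies $\Lambda$ with $\Q^n$. We use the following elementary fact. If a positive semidefinite form on $\Lambda_\R$ has kernel $R$ and rank $\rho(\Lambda)$, and has rank $\rho(\Lambda')$ on a subspace $\Lambda'_\R$, then
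\begin{equation}\label{eqn:rankdrop}
\dim\bigl(\Lambda_\R/(R+\Lambda'_\R)\bigr)=\rho(\Lambda)-\rho(\Lambda').
\end{equation}

\subsection{The moderate part}
Suppose that all elements of $\Lambda$ have height $O(m_0)$. Let $\rho(\Lambda)$ be the rank of the quadratic form $\lim\hh/m_0$ on $\Lambda_\R$. Let $Z_\Lambda\subset\cA^n$ be the locus over $\Qb$ of a basis of $\Lambda$, and put $d(\Lambda):=\dim Z_\Lambda$. For $\Lambda=0$ we have $Z_\Lambda=S$.

\begin{proposition}\label{prop:moderate}
We have $\dim\Lambda\leq\kappa\bigl(g\rho(\Lambda)+(2g^2+1)d(\Lambda)\bigr)$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be a counterexample of least dimension, and write $\rho=\rho(\Lambda)$ and $d=d(\Lambda)$. If $d=0$, then $A$ and $\Lambda$ are defined over $\Qb$. The N\'eron--Tate pairing is positive definite on $A(\Qb)\otimes\R$, so $\rho=\dim\Lambda$. This is impossible, as $\kappa g\geq1$. Hence $d\geq1$.

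Let $R\subset\Lambda_\R$ be the kernel of the limit form. There is a subspace $R'\subset R$, of codimension at most $2g$, which is nowhere immersive on $Z_\Lambda$. Indeed, either $R$ itself is nowhere immersive, or \eqref{eqn:trick} applies on the smooth locus of $Z_\Lambda$.

Let $\cL$ be a leaf for $R'$ through a point $z\in Z_\Lambda(\C)$ which lies in no proper closed subset defined over $\Qb$. The fibre of $\cA$ below $z$ is simple, with the same endomorphism ring as $A$, and the coordinates of $z$ are linearly independent. If $\cL$ is not contained in a fibre, Lemma \ref{lemma:gao} gives
\[
\dim\Lambda\leq\kappa\bigl(d+g(\rho+2g)\bigr)\leq\kappa\bigl(g\rho+(2g^2+1)d\bigr),
\]
contrary to our assumption.

So $\cL$ lies in a fibre. Let $\Lambda'\subsetneq\Lambda$ be as in Lemma \ref{lemma:ax}, with invariants $\rho'$ and $d'$. Then $\cL$ lies in the fibre of $Z_\Lambda\to Z_{\Lambda'}$ through $z$. By the choice of $z$, it follows that $1\leq\dim\cL^{\Zar}\leq d-d'$. By Lemma \ref{lemma:ax} and \eqref{eqn:rankdrop},
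\begin{align*}
\dim\Lambda-\dim\Lambda'&\leq\kappa\bigl(d-d'+g(\rho-\rho'+2g)\bigr)\\
&\leq\kappa\bigl(g(\rho-\rho')+(2g^2+1)(d-d')\bigr).
\end{align*}
Thus $\Lambda'$ is a smaller counterexample, a contradiction.
\end{proof}

\subsection{The large part}
Now let $m_1,\ldots,m_k$ be as in section \ref{sec:large}. Suppose $\Lambda=\Lambda_1\oplus\ldots\oplus\Lambda_k$, where every nonzero element of $\Lambda_j$ has height $\asymp m_j$. Let $\rho(\Lambda)$ be the rank of the quadratic form
\[
(\lambda_1,\ldots,\lambda_k)\mapsto\lim\hh\Bigl(\sum_j\lambda_j/\sqrt{m_j}\Bigr)
\]
on $\Lambda_\R$. Let $Y_\Lambda=\prod Y_j$, where $Y_j$ is the locus of a basis of $\Lambda_j$ over $F(m_j)$, and put $d(\Lambda):=\dim Y_\Lambda$.

\begin{proposition}\label{prop:largepart}
We have $\dim\Lambda\leq\kappa\bigl(g\rho(\Lambda)+d(\Lambda)\bigr)$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be a counterexample of least dimension. It is nonzero, and we discard any zero summands. By Proposition \ref{prop:vojta}, the kernel $R$ of the quadratic form is nowhere immersive on the complex variety $Y=Y_\Lambda$. So on a dense Zariski open subset $Y'\subset Y$, the common kernel of the forms $\theta_\lambda$, $\lambda\in R$, is a nonzero subbundle $\mathcal K$ of the tangent bundle.

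To argue as before, we need a leaf for which the subspace in Lemma \ref{lemma:ax} respects the direct sum decomposition. Define
\[
\Lambda'_j:=\{\lambda\in\Lambda_j:\theta_\lambda|_{\mathcal K}=0\},\qquad\Lambda':=\bigoplus_j\Lambda'_j .
\]
Let $t\in(\R^\times)^k$ act on $\Lambda_\R$ and on $TY=\bigoplus TY_j$, by $t_j$ on the $j$th summand. Since $\theta_\lambda(tw)=\theta_{t\lambda}(w)$, the common kernel for $t^{-1}R$ is $t\mathcal K$.

The elements of $\Lambda'$ kill $t\mathcal K$ for every $t$. For each $\lambda\in\Lambda-\Lambda'$, the pairs $(t,y)$ such that $\theta_\lambda$ kills $t\mathcal K_y$ form a subset of measure zero in $(\R^\times)^k\times Y'(\C)$. Choose $(t,y)$ outside these countably many subsets, and such that the fibre of $Y\to Y_{\Lambda'}$ through $y$ has dimension $d(\Lambda)-d(\Lambda')$.

Let $\cL$ be the leaf for $t^{-1}R$ through $y$. By construction, the subspace attached to $\cL$ in Lemma \ref{lemma:ax} is exactly $\Lambda'$. So $\Lambda'\neq\Lambda$, and $\cL$ lies in the fibre just mentioned. As $t\Lambda'_\R=\Lambda'_\R$, Lemma \ref{lemma:ax} and \eqref{eqn:rankdrop} give
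\[
\dim\Lambda-\dim\Lambda'\leq\kappa\bigl(d(\Lambda)-d(\Lambda')+g(\rho(\Lambda)-\rho(\Lambda'))\bigr).
\]
Thus $\Lambda'$ is a smaller counterexample, a contradiction.
\end{proof}

\subsection{Completion of the proof}
In Theorem \ref{thm:main3} we may replace $V$ by a generically finite cover of a dense open subset, and $\cA$ by an isogenous abelian scheme.

Suppose first that the geometric generic fibre is simple. We may assume that the abelian scheme is pulled back along a dominant morphism $V\to S$, with $S\subset\mathbb A_g$ as above. Suppose there is a generic point $v$ of $V$, above $s$, with
\[
\mu_{r+1}(x_1(v),\ldots,x_n(v))=o(m_0).
\]
The span $\Lambda$ of the $x_i(v)$ in $A(\Qs)\otimes\Q$ has dimension $n$, since $v$ is generic.

For each positive sequence $m$, the elements of $\Lambda$ of height $O(m)$ form a subspace. These subspaces are totally ordered, so there are finitely many. Choosing complements, we can write
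\[
\Lambda=\Lambda_0\oplus\Lambda_+,\qquad\Lambda_+=\Lambda_1\oplus\ldots\oplus\Lambda_k,
\]
where $\Lambda_0$ is as in Proposition \ref{prop:moderate} and $\Lambda_+$ is as in Proposition \ref{prop:largepart}.

The normalised bases of $\Lambda_0$ and $\Lambda_+$ are obtained from the $x_i(v)$ by matrices of norm $O(m_0^{-1/2})$. So $\rho(\Lambda_0)\leq r$ and $\rho(\Lambda_+)\leq r$. By \eqref{eqn:ST}, the point $s$ and the bases of $\Lambda_0,\ldots,\Lambda_{j-1}$ are defined over $F(m_j)$. By additivity of transcendence degrees, $d(\Lambda_0)+d(\Lambda_+)\leq\dim V$. Adding the two propositions, we obtain
\begin{equation}\label{eqn:simple}
n\leq\kappa\bigl(2gr+(2g^2+1)\dim V\bigr).
\end{equation}
We have $\kappa\leq2$ always, and $\kappa=1/g$ when $\End(A)=\Z$. This proves all the claims for a simple generic fibre.

In general, we may assume that $\cA$ is a product of abelian schemes with simple geometric generic fibres, of dimensions $g_1,\ldots,g_l$. Suppose that $\mu_{r+1}$ has limit zero at a generic point of $V$. Let $n_i$ be the rank of the projections of the sections to the $i$th factor, so that $n\leq\sum n_i$. Projection multiplies $\hh$ by at most a constant, so \eqref{eqn:simple} applies to $n_i$ independent sections among these projections. Hence
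\[
n\leq\sum_i\bigl(4g_ir+(4g_i^2+2)\dim V\bigr)\leq4gr+(4g^2+2)\dim V .
\]
This completes the proof of Theorem \ref{thm:main3}.

\section{Proof of Theorem \ref{thm:main1}, and sharpness}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm:main1} and Corollary \ref{cor:regulator}}
Put $n:=21g^2(r+2g)+1$. We claim that there is $c'=c'(g,r)>0$ such that
\begin{equation}\label{eqn:claim}
\mu_{r+1}(\iota(P_1),\ldots,\iota(P_n))\geq c'
\end{equation}
for every curve $C$ of genus $g$ over $\Qb$ and all points $P_i\in C(\Qb)$ with linearly independent images. We also claim that the bound $c'h_F(J)$ holds when $J$ is simple.

Suppose that one of these claims fails. Let $X$ be the universal curve over the moduli space of curves of genus $g$ with level $3$ structure. A sequence of counterexamples, with $c'\to0$, defines a $\Qs$-point of the $n$th fibre power of $X$. Let $V$ be its locus over $\Qb$, so that the point is generic in $V$. Let $S$ be the image of $V$ in the moduli space.

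Put $m:=\dim V-\dim S$. Some $m$ of the points $P_i$ form a generic point of $X^m_S$. The limit of $\mu_{r+1}$ for the corresponding vectors $P_i^\flat$ is zero. So Theorem \ref{thm:main2}(1) gives $(g-1)m<2gr+3g^2$, and therefore
\[
\dim V\leq3g-3+m\leq4r+9g .
\]
The $\iota(P_i)$ define $n$ sections of the Jacobian over $V$. They are linearly independent, since a relation between them would hold for almost all members of the sequence. For the second claim, the Jacobians in the sequence are simple, so the geometric generic fibre is simple too. In both cases Theorem \ref{thm:main3} gives
\[
n\leq4gr+(4g^2+2)(4r+9g)\leq20g^2r+41g^3<n .
\]
This contradiction proves the claims.

If each of $n$ vectors is within distance $\sqrt c$ of a subspace of dimension at most $r$, then $\mu_{r+1}\leq nc$. So Theorem \ref{thm:main1} holds with $c=c'/(2n)$.

For Corollary \ref{cor:regulator}, the sum of the principal minors of size $r+1$ of the Gram matrix is the $(r+1)$th elementary symmetric function of its eigenvalues. By \eqref{eqn:claim} this is at least $(c')^{r+1}$. So one of these minors is at least $(c')^{r+1}/\binom n{r+1}$.

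\subsection{Sharpness of Theorem \ref{thm:main2}}
Both parts of Theorem \ref{thm:main2} fail trivially when $n\leq r$. Suppose that $n>r$ and $(g-1)n\leq gr$, that is, $g(n-r)\leq n$. Choose an integral $(n-r)\times n$ matrix all of whose maximal minors are nonzero. For each fibre $C$ it defines a map $C^n\to J^{n-r}$.

By Rado's theorem, as in Lemma \ref{lemma:rado}, at a general point the differential of this map sends any $g(n-r)$ coordinate directions to independent vectors. So the map is dominant, and the preimages of torsion points form a Zariski dense set of tuples of rank at most $r$. Thus part (1) fails in this range.

If $(g-1)n<gr$, the same computation shows that every coordinate is non-constant on the components of the fibres through general points. Such a component contains a dense set of algebraic points whose coordinates all have height larger than any given bound. So part (2) fails whenever $(g-1)n<gr$.

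\end{document}
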